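\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Griff}{Griff}

\title{Nori's theorem with integer coefficients and Lawson homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a very general hypersurface section, of degree $d$ and dimension $n$, of a smooth projective variety $Y$, and put $k=[\frac{n+1}{d}]$. We prove that, for $p\geq k+2\lceil\sqrt{k+1}\,\rceil$ and $m<n$, the image of the cycle map $L_pH_m(X)\to H_m(X,\ZZ)$ consists of restrictions of integral classes on $Y$. This is an integral form of Nori's theorem on cycle classes, and the degree need not be large. For a hypersurface in projective space, $k$ is the Hodge coniveau, and we deduce that every subvariety of dimension at least $k+2\lceil\sqrt{k+1}\,\rceil$ has degree divisible by $d$. For instance, the integral Hodge conjecture fails on a very general cubic for cycles of every dimension between $n/3+O(\sqrt n)$ and $n/2$. A companion injectivity theorem gives torsion classes in the top step of the s-filtration.
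\end{abstract}

\maketitle
\tableofcontents

The Lawson homology groups of a complex projective variety $X$ are the homotopy groups
$$L_pH_m(X)=\pi_{m-2p}(Z_p(X))$$
of its spaces of algebraic cycles. For $m=2p$ one recovers the group of $p$-cycles modulo algebraic equivalence, and for $p=0$ one recovers singular homology. The s-maps of Friedlander and Mazur \cite{FM} lower $p$ by one, and their composition is the generalized cycle map
$$cyc_{p,m}:L_pH_m(X)\stackrel{s}{\to}L_{p-1}H_m(X)\stackrel{s}{\to}\cdots\stackrel{s}{\to}H_m(X,\ZZ).$$
Its image is made of the homology classes swept out by families of $p$-cycles.

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$. Its primitive cohomology has Hodge coniveau $k=[\frac{n+1}{d}]$, and for $p\leq k$ the maps $cyc_{p,m}$ are expected to be rational isomorphisms. Voineagu \cite{Voin}, building on a construction of Lewis \cite{Le}, proved this for generic hypersurfaces that carry enough $k$-planes. He also observed that $cyc_{p,m}$ is surjective with integer coefficients for $m>n$, and for $m\leq 2k$, $m\neq n$, when $X$ contains a $k$-plane \cite[Proposition 3.3]{Voin}. Hu and Wu \cite{HW} have recently shown that $cyc_{1,m}$ is surjective for every Fano hypersurface. We are concerned here with the range $p>k$, $m<n$. For $m$ even, $H_m(X,\ZZ)$ is then infinite cyclic, and a linear section represents $d$ times a generator. The question is whether algebraic cycles produce anything more.

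The guiding result for large degree is Nori's connectivity theorem \cite{No}, made effective by Paranjape \cite{Par} and applied to the s-filtration by Friedlander \cite{Fr}. It says that, as far as rational cohomology in families can tell, a very general hypersurface section of large degree has the same cycles of positive dimension as the ambient variety. This does not address our question, which concerns a finite group. Moreover, the connectivity theorem is false with finite coefficients, because every class on a fibre then extends to the total space after an \'etale base change. Integral results have come from specialization instead, as in the work of Koll\'ar \cite{Ko}, Bloch and Esnault \cite{BE}, and Soul\'e and Voisin \cite{SoV}. Griffiths and Harris \cite{GH} conjectured that $d$ divides the degree of every curve on a very general threefold hypersurface of degree $d\geq 6$. Paulsen \cite{Pau} refined Koll\'ar's method to prove this, and its analogue in each dimension, for a set of degrees of positive density. These degrees are very large compared with $n$.

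In this paper we prove an integral theorem that applies in small degree as well, in particular to Fano hypersurfaces. Let $Y$ be any smooth projective variety of dimension $n+1$, let $j:X\hookrightarrow Y$ be a very general hypersurface section of degree $d$, and set
\begin{equation}\label{delta}
\delta(p)=\max_{1\leq a\leq p}\,(p+1-a)\bigl(a(d-1)+p-n-1\bigr).
\end{equation}
Our main result, Theorem \ref{main}, asserts that
\begin{align*}
cyc_{p,m}(L_pH_m(X))&\subset j^*H_{m+2}(Y,\ZZ)&&\text{if }0<n-m<\delta(p),\\
Ker\bigl(j^*:L_{p+1}H_{m+2}(Y)\to L_pH_m(X)\bigr)&\subset Ker(cyc_{p+1,m+2})&&\text{if }0<n-m\leq\delta(p).
\end{align*}
Both conditions hold for all $m$ with $2p\leq m<n$ as soon as $p$ is at least
\begin{equation}\label{p0}
p_0=\min\Bigl\{\,k+2\bigl\lceil\sqrt{k+1}\,\bigr\rceil,\ \Bigl\lceil\frac{2n+2}{d+2}\Bigr\rceil\,\Bigr\}.
\end{equation}
So the conclusion begins within $O(\sqrt k)$ of the Hodge coniveau. On a very general hypersurface in $\PP^{n+1}$, every subvariety of dimension at least $p_0$ therefore has degree divisible by $d$ (Corollary \ref{degree}). The Lefschetz theorem gives this above dimension $n/2$, and we replace $n/2$ by $n/d+O(\sqrt n)$. At the other extreme $d\geq 2n$ we have $p_0=1$, and the statement becomes the conjecture of Griffiths and Harris.

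The proof uses no Hodge theory. We pull the cycles back to the hypersurfaces whose equation is a sum of $a$ products of $d$ linear forms. The cone $\sum_i\prod_jy_{ij}=0$ carries a local motivic class of degree $ad-1$ whose weight is only $a-1$. We multiply the cycle by this class. For reasons of weight, the product vanishes wherever the linear forms have few common zeros. The remaining parameters have large codimension, so a local Lefschetz theorem shows that the product vanishes topologically everywhere. Finally we evaluate it where the equation is identically zero, and there it computes the class of the cycle modulo the class of $X$. The Lefschetz theorem we use is a sheaf-theoretic relative of the connectivity theorems of Deligne, Fulton and Hansen \cite{FuL}. The fact that direct images from covers keep their perversity bounds with finite coefficients is also exploited by Bhatt \cite{Bh}.

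There are four sections and an Appendix. The first section fixes notation and collects the comparison theorems that we need. The second constructs the local class and estimates the dimension of the bad parameters. The third proves the main theorem, together with a bound on the codimension of the hypersurfaces for which it can fail. The fourth gives applications to degrees of subvarieties, to the integral Hodge conjecture and to the s-filtration. The Appendix proves the two vanishing results used along the way.

\section{Notations and Recollection}

Varieties are reduced separated schemes of finite type over $\CC$. We write $[x]$ and $\lceil x\rceil$ for the floor and the ceiling of $x$, and $C_{p,m}(X)$ for the cokernel of $cyc_{p,m}$. For $X$ smooth and projective, we let
$$S_i=Ker\bigl(s^i:L_rH_{2r}(X)\to L_{r-i}H_{2r}(X)\bigr).$$
The groups $0=S_0\subset S_1\subset\cdots\subset S_r=\Griff_r(X)$ form the s-filtration. Gysin maps commute with $s$.

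Throughout, $Y$ is a connected smooth projective variety of dimension $N=n+1$, and $H$ is an ample and globally generated line bundle on $Y$, with $h=c_1(H)$. We fix $d\geq 2$ and put
$$V=H^0(Y,H),\qquad V_d=H^0(Y,H^{\otimes d}).$$
The numbers $k$, $\delta(p)$ and $p_0$ depend only on $n$ and $d$, and are as in the introduction. We also fix a countable algebraically closed subfield $F\subset\CC$ over which $Y$ and $H$ are defined.

\begin{definition}
For a hypersurface $X\in\PP(V_d)$, let $c(X)$ be the codimension of the smallest closed subvariety of $\PP(V_d)$ that is defined over $F$ and contains the point $X$. We say that $X$ is very general if $c(X)=0$.
\end{definition}

Let $M\geq 2$ be an integer and $\Lambda=\ZZ/M$. For a variety $T$, we denote by $DM(T)$ the category of cdh-motives over $T$ with coefficients in $\Lambda$. We use the following results of Cisinski and D\'eglise \cite{CD1,CD2}.

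\begin{enumerate}
\item The categories $DM(T)$ satisfy the formalism of the six operations. This includes localization, homotopy invariance, purity for smooth pairs, and proper and smooth base change.
\item For $T$ smooth, $\Hom(\Lambda,\Lambda(b)[i])$ is the motivic cohomology group $H^i(T,\Lambda(b))$. It vanishes for $b<0$.
\item There are exact monoidal realization functors $DM(T)\to D(T^{an},\Lambda)$, written $A\mapsto A^{an}$. They commute with inverse images and with extension by zero, and they send $\Lambda(1)$ to $\mu_M\simeq\Lambda$. They are obtained from the \'etale realization by passing to the classical topology.
\end{enumerate}

If $K\subset T$ is closed, $\Lambda_K$ is the direct image of the unit object of $K$. For any morphism $f$ we have $f^*\Lambda_K=\Lambda_{f^{-1}K}$. We put
$$H^i_K(T,A)=\Hom(\Lambda_K,A[i]),\qquad H^i_c(T,\Lambda(b))=H^i(\overline T,u_!\Lambda(b)),$$
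where $u:T\to\overline T$ is a compactification. The same notation is used for complexes of sheaves in the classical topology.

\begin{theorem}[\cite{SV}, \cite{FL}, \cite{FW}, \cite{FHW}]\label{comp}
For a smooth projective variety $X$ of dimension $n$, there are isomorphisms
$$L_pH_m(X,\Lambda)\simeq H^{2n-m}(X,\Lambda(n-p)).$$
They carry Gysin maps to pull-backs. Under Poincar\'e duality, they carry $cyc_{p,m}$ to the realization map.
\end{theorem}

\begin{proposition}\label{lift}
Let $X$ be smooth and projective of dimension $n$, and let $\xi\in H_m(X,\ZZ)$. Suppose that $\xi$ lies in the image of $cyc_{p,m}$, or that $\xi$ is supported on a closed algebraic subset of dimension at most $m-p$. Then, for every $M$, the reduction of $\xi$ modulo $M$ is the realization of an element of $H^{2n-m}(X,\Lambda(n-p))$.
\end{proposition}

\begin{proof}
The first case follows from Theorem \ref{comp}. In the second case, put $i=2n-m$ and $b=n-p$. The support $Z$ has a stratification by smooth varieties of codimensions $e\geq i-b$ in $X$. By purity, the realization map in degree $i'$ with supports in one stratum is the realization map of that stratum in degree $i'-2e$ and weight $b-e$. By the Beilinson--Lichtenbaum conjecture, proved by Rost and Voevodsky \cite{Voe}, this map is bijective for $i'\leq b+e$ and injective for $i'=b+e+1$. (If $b<e$ this is trivially true.) Since $i\leq b+e$, the localization sequences show that $H^i_Z(X,\Lambda(b))\to H^i_Z(X^{an},\Lambda)$ is bijective.
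\end{proof}

\section{About sums of products of linear forms}

For $a\geq 1$, consider the form and the affine cone
$$Q_a=\sum_{i=1}^a y_{i1}y_{i2}\cdots y_{id},\qquad C_a=\{Q_a=0\}\subset\Af^{ad}.$$
Ax \cite{Ax} used these forms to show that his divisibility theorem for numbers of points is sharp. In this section we construct a cohomology class that reflects the same phenomenon.

\begin{definition}
A cohomology class of degree $i$ of a complex $R$ of $\Lambda$-modules is unimodular if the corresponding morphism $\Lambda[-i]\to R$ has a left inverse in the derived category. A motivic class is unimodular if its realization is.
\end{definition}

By the K\"unneth formula, exterior products of unimodular classes with compact supports are unimodular. A class whose image under a morphism of complexes is unimodular is itself unimodular.

\begin{proposition}\label{theta}
There is a unimodular class
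$$\theta\in H^{ad-1}_{\{0\}}(C_a,\Lambda(a-1)).$$
\end{proposition}

\begin{proof}
Let $u:C_a\to\overline C_a$ be the projective closure. The variety $\overline C_a\setminus\{0\}$ is a line bundle whose zero section is the part at infinity. Homotopy invariance gives $H^*(\overline C_a\setminus\{0\},u_!\Lambda(b))=0$, so the natural map
$$H^*_{\{0\}}(C_a,\Lambda(b))\to H^*_c(C_a,\Lambda(b))$$
is bijective. It is therefore enough to find a unimodular class $\theta_a$ in $H^{ad-1}_c(C_a,\Lambda(a-1))$. We will use that cohomology with compact supports vanishes in negative weights (Appendix, Proposition \ref{weight}), and that
$$H^i_c(Z\times\Af^e,\Lambda(b))=H^{i-2e}_c(Z,\Lambda(b-e)).$$

Let $\eta\in H^1_c(\Gm,\Lambda(0))$ be the boundary of the unit class of $\{0\}\subset\Af^1$. It is unimodular. For $e\geq 1$, let $D_e\subset\Af^e$ be the union of the coordinate hyperplanes. Since $H^e_c(\Af^e,\Lambda(0))=0$, the class $\eta^{\times e}\in H^e_c(\Gm^e,\Lambda(0))$ is the boundary of a class
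$$\epsilon_e\in H^{e-1}_c(D_e,\Lambda(0)),$$
which is unimodular. We take $\theta_1=\epsilon_d$.

Now let $a\geq 2$, and let $C'\subset C_a$ be the closed subset on which $y_{a1}\cdots y_{a,d-1}=0$. Outside $C'$ we can solve the equation for $y_{ad}$. Thus
$$C'=C_{a-1}\times D_{d-1}\times\Af^1,\qquad C_a\setminus C'\simeq\Af^{(a-1)d}\times\Gm^{d-1}.$$
The exterior product of $\theta_{a-1}$, of $\epsilon_{d-1}$ and of the generator of $H^2_c(\Af^1,\Lambda(1))$ is a unimodular class in $H^{ad-1}_c(C',\Lambda(a-1))$. The obstruction to extending it to $C_a$ lies in $H^{ad}_c(C_a\setminus C',\Lambda(a-1))$. This group is zero because $a-1<(a-1)d$. Any extension will serve as $\theta_a$.
\end{proof}

We shall substitute sections of $H$ for the variables $y_{ij}$. For a tuple $L\in V^e$, let $Y_L\subset Y$ be the set of its common zeros.

\begin{lemma}\label{codim}
For $u\geq 0$, the closed subset $\Sigma_{e,u}=\{L\in V^e:\dim Y_L\geq u\}$ has codimension at least $(u+1)(e-N+u)$ in $V^e$.
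\end{lemma}

\begin{proof}
The set is empty if $u>N$, and there is nothing to prove if $e-N+u\leq 0$. This covers $e=0$, and we argue by induction on $e$. Let $(L',l)\in\Sigma_{e,u}$, with $l\in V$. One possibility is that $L'\in\Sigma_{e-1,u+1}$, which is a condition of codimension at least $(u+2)(e-N+u)$. Otherwise $\dim Y_{L'}=u$, and $l$ vanishes on one of the finitely many $u$-dimensional components of $Y_{L'}$. Since $V$ defines a finite morphism to projective space, this imposes at least $u+1$ linear conditions on $l$. The codimension of this second locus is thus at least $(u+1)(e-1-N+u)+(u+1)$.
\end{proof}

\section{The Lawson homology groups of a very general hypersurface}

We first prove a statement about families. It allows slightly general coefficients, so that it gives both halves of the main theorem.

\begin{theorem}\label{family}
Let $T$ be a connected smooth quasi-projective variety with a quasi-finite morphism to $\PP(V_d)$. Let $\cX\subset Y\times T$ be the corresponding family of hypersurfaces, and put $c=\dim\PP(V_d)-\dim T$. Assume that
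$$2\leq 2p\leq m\leq n,\qquad n-m+c<\delta(p).$$
Let $A\in DM(Y\times T)$ be a finite iterated extension of objects $\Lambda(b)[i]$ with $b\leq N-p$ and $i\leq 2N-m$. Let $\zeta\in H^0_{\cX}(Y\times T,A)$, and let $\gamma\in H^0(Y\times T,A^{an})$ be its realization, with the support forgotten. Then, for every $t\in T$, the restriction $\gamma_t$ of $\gamma$ to $Y\times\{t\}$ belongs to $dh\cdot H^{-2}(Y,A^{an}_t)$.
\end{theorem}

\begin{proof}
Choose $a$ realizing the maximum in (\ref{delta}), and put $q=p+1-a$, so that $1\leq q\leq p$. The hypothesis reads $q(ad-n-2+q)>n-m+c$. The right side is non-negative, so the second factor on the left is positive. Hence
\begin{equation}\label{ineq}
u(ad-n-2+u)>n-m+c\qquad\text{for all }u\geq q.
\end{equation}

Let $\widetilde E$ be the complement of the zero section in the total space of $H^{-1}$, and let $E=\widetilde E/\mu_d$. Then $E\to Y$ is the $\Gm$-bundle attached to $H^{-d}$. Elements of $V$ are functions on $\widetilde E$, and elements of $V_d$ are functions on $E$. Let $\widehat T\to T$ be the pull-back of the $\Gm$-bundle $V_d\setminus\{0\}\to\PP(V_d)$, and let $g:\widehat T\to V_d$ be the natural quasi-finite map. We keep the letter $A$ for the inverse image of $A$ on $E\times\widehat T$. By the Gysin sequence of $E\to Y$, it suffices to show that $\gamma$ pulls back to zero on $E\times\widehat T$.

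On $E\times V_d$, consider
$$Z=\{(v,f):f(v)=0\},\qquad B=(1\times g)_*A,\qquad \cB=R(1\times g)_*A^{an}.$$
The subsets $Z$ and $\cX$ have the same inverse image in $E\times\widehat T$. By adjunction, $\zeta$ thus defines a morphism $z:\Lambda_Z\to B$. Adjunction also gives a morphism $B^{an}\to\cB$. The composition
$$\Lambda\to\Lambda_Z\stackrel{z^{an}}{\longrightarrow}B^{an}\to\cB$$
is the pull-back of $\gamma$, viewed in $H^0(E\times V_d,\cB)=H^0(E\times\widehat T,A^{an})$. Let $\cB_0$ and $\gamma_0\in H^0(E,\cB_0)$ be the restrictions of $\cB$ and of this class to $E\times\{0\}$. The map $g$ commutes with scaling and $A$ comes from $Y\times T$, so $\cB$ is conic in the variable $f$. Therefore
$$H^0(E\times V_d,\cB)\to H^0(E,\cB_0)$$
is bijective \cite[\S3.7]{KS}. We are reduced to proving that $\gamma_0=0$.

Put $W=V^{ad}$ and $P=(\widetilde E\times W)/\mu_d$, where $\omega\in\mu_d$ acts freely by $(v,L)\mapsto(\omega v,\omega^{-1}L)$. Write $\bar v$ for the image of $v$ in $E$. We have morphisms
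\begin{align*}
ev&:P\to\Af^{ad},& [v,L]&\mapsto L(v),\\
\Phi&:P\to V_d,& [v,L]&\mapsto Q_a(L),\\
\Psi&:P\to E\times V_d,& [v,L]&\mapsto(\bar v,Q_a(L)),
\end{align*}
and $\Psi^{-1}(Z)=ev^{-1}(C_a)$. Let $K=ev^{-1}(0)$. The class of Proposition \ref{theta} is a morphism $\theta:\Lambda_{\{0\}}\to\Lambda_{C_a}(a-1)[ad-1]$ in $DM(\Af^{ad})$. Composing $ev^*\theta$ with $\Psi^*z$, we obtain
$$\beta\in H^{ad-1}_K(P,\Psi^*B(a-1)).$$
Let $\beta^{top}\in H^{ad-1}_K(P,\Psi^*\cB)$ be the image of its realization.

Finally, let $W^\circ\subset W$ be the open set where $\dim Y_L<q$, and let $P^\circ=(\widetilde E\times W^\circ)/\mu_d$. The theorem follows from three statements:

\smallskip
1) The restriction of $\beta$ to $P^\circ$ is zero.

2) The restriction map $H^{ad-1}_K(P,\Psi^*\cB)\to H^{ad-1}_{K\cap P^\circ}(P^\circ,\Psi^*\cB)$ is injective.

3) If $\beta^{top}=0$, then $\gamma_0=0$.

\medskip\noindent\textbf{Proof of 1).}
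The origin is not in $W^\circ$, so $\mu_d$ acts freely on $W^\circ$. The projection $\pi:P^\circ\to W^\circ/\mu_d$ is smooth, with fibre $\widetilde E$. The intersection of $K$ with the fibre over $L$ is the inverse image of $Y_L$, and it has codimension greater than $N-q$.

By smooth base change, $\Psi^*B(a-1)$ is an iterated extension of shifts of the objects $\Phi^*g_*\Lambda(b+a-1)$, where
$$b+a-1\leq N-p+a-1=N-q.$$
On $P^\circ$ the map $\Phi$ factors through $\pi$. By Proposition \ref{weight}, each of these objects has zero cohomology on $P^\circ$ with supports in $K\cap P^\circ$. So the group containing the restriction of $\beta$ is zero.

\medskip\noindent\textbf{Proof of 2).}
Let $K'=K\setminus P^\circ$. The kernel in question is a quotient of $H^{ad-1}_{K'}(P,\Psi^*\cB)$. The complex $\Psi^*\cB$ is an iterated extension of the complexes $\Phi^*Rg_*\Lambda[i]$ with $i\leq 2N-m$. It is therefore enough to prove that
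\begin{equation}\label{van}
H^e_{K'}(P,\Phi^*Rg_*\Lambda)=0\qquad\text{for }e\leq 2N-m+ad-1.
\end{equation}
Stratify $K'$ by the locally closed subsets $K_u$, $q\leq u\leq N$, on which $\dim Y_L=u$. We apply Proposition \ref{depth} on the \'etale cover $\widetilde E\times W$ of $P$. Together with Lemma \ref{codim}, it shows that the exceptional inverse image of $\Phi^*Rg_*\Lambda$ on $K_u$ has no cohomology sheaves in degrees less than
$$e_u=2(N-u)+(u+1)(ad-N+u)-c.$$
By (\ref{ineq}),
$$e_u-(2N-m+ad-1)=u(ad-n-2+u)-(n-m+c)>0,$$
and (\ref{van}) follows.

\medskip\noindent\textbf{Proof of 3).}
Let
$$E'=\{(v,l)\in\widetilde E\times V:l(v)=1\}/\mu_d.$$
Since $V$ has no base points, $E'\to E$ is a bundle of affine spaces. Let $\cB'_0$ and $\gamma'_0$ be the pull-backs of $\cB_0$ and $\gamma_0$ to $E'$. It suffices to show that $\gamma_0'=0$. Define
$$\iota:E'\times C_a\to P,\qquad([v,l],y)\mapsto[v,(y_{ij}\,l)_{i,j}].$$
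The map $ev\circ\iota$ is the projection to $C_a$. We have $Q_a((y_{ij}l))=Q_a(y)\,l^d=0$, so $\Psi\circ\iota$ is the projection to $E\times\{0\}\subset Z$. Consequently $\iota^*\beta^{top}$ is the exterior product $\gamma'_0\times\theta^{an}$, in the cohomology of the complex
$$R\Gamma_{E'\times\{0\}}(E'\times C_a,pr_1^*\cB'_0)\simeq R\Gamma(E',\cB'_0)\otimes^L_\Lambda R\Gamma_{\{0\}}(C_a,\Lambda).$$
Because $\theta$ is unimodular, exterior product with $\theta^{an}$ is injective. Hence $\beta^{top}=0$ implies $\gamma_0'=0$.
\end{proof}

The next lemma puts a single hypersurface into such a family.

\begin{lemma}\label{spread}
Let $X\in\PP(V_d)$ be smooth. Suppose given a motivic cohomology class on $X$, or a motivic cohomology class on $Y$ that restricts to zero on $X$. Then there are a variety $T$ as in Theorem \ref{family}, with $c=c(X)$ and $\cX\to T$ smooth, and a point $t\in T$ with $\cX_t=X$, such that the given class is the fibre at $t$ of a class on $\cX$, respectively of a class on $Y\times T$ that restricts to zero on $\cX$.
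\end{lemma}

\begin{proof}
Let $R\subset\PP(V_d)$ be the smallest closed $F$-subvariety containing the point $X$. Its function field is a subfield of $\CC$. Motivic cohomology commutes with filtered limits of smooth schemes along affine maps \cite[Lemma 3.9]{MVW}. So the class, and in the second case the vanishing of its restriction, descend to a finitely generated extension of $F(R)$ inside $\CC$. They then spread out over a smooth affine model $T_0$ of that field. After shrinking $T_0$, we may assume that it maps smoothly to the smooth locus of $R$ and parametrizes smooth hypersurfaces. The embedding of $F(T_0)$ in $\CC$ defines a complex point $t$, at which we recover the given data. Take for $T$ a connected locally closed subvariety of $T_0\otimes_F\CC$ that contains $t$ and is \'etale over $R\otimes_F\CC$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
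Let $j:X\hookrightarrow Y$ be a smooth member of $\PP(V_d)$, and let $2\leq 2p\leq m\leq n$.

a) Assume that $n-m+c(X)<\delta(p)$. Let $\xi\in H_m(X,\ZZ)$ lie in the image of $cyc_{p,m}$, or be supported on a closed algebraic subset of dimension at most $m-p$. Then $j_*\xi\in dh\cap H_{m+2}(Y,\ZZ)$. If $m<n$, then $\xi\in j^*H_{m+2}(Y,\ZZ)$.

b) Assume that $m<n$ and $n-m+c(X)\leq\delta(p)$. Let $\alpha\in L_{p+1}H_{m+2}(Y)$. If $j^*\alpha\in L_pH_m(X)$ is zero, or merely divisible by every positive integer, then $\alpha$ maps to zero in $H_{m+2}(Y,\ZZ)$.
\end{theorem}

\begin{proof}
a) Fix $M$. By Proposition \ref{lift} and Lemma \ref{spread}, the reduction of $\xi$ modulo $M$ is the realization, on the fibre over $t$, of an element of
$$H^{2n-m}(\cX,\Lambda(n-p))\simeq H^{2N-m}_{\cX}(Y\times T,\Lambda(N-p)).$$
We apply Theorem \ref{family} with $A=\Lambda(N-p)[2N-m]$. It shows that the Poincar\'e dual of $j_*\xi$ is a multiple of $dh$ modulo $M$, so that it pulls back to zero in $H^{2N-m}(E,\ZZ/M)$. This holds for every $M$, and $H^{2N-m}(E,\ZZ)$ is finitely generated. Therefore the integral class pulls back to zero on $E$. By the Gysin sequence,
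$$j_*\xi=dh\cap\sigma=j_*j^*\sigma$$
for some $\sigma\in H_{m+2}(Y,\ZZ)$. For $m<n$ the map $j_*$ is injective on $H_m(X,\ZZ)$, by the weak Lefschetz theorem.

b) Let $M'\geq 1$, and take $M=d\,(h^N)M'$, where $(h^N)$ is the degree of $H$. By Theorem \ref{comp}, $\alpha$ gives a class in $H^{2n-m}(Y,\Lambda(n-p))$ whose restriction to $X$ is zero. Lemma \ref{spread} extends it to a class $\alpha_T$ on $Y\times T$ that vanishes on $\cX$. Define $A$ by the triangle
$$A\to\Lambda(1)[2]\stackrel{\alpha_T}{\longrightarrow}\Lambda(N-p)[2N-m]\to A[1].$$
Thus $A$ is an extension of $\Lambda(1)[2]$ by $\Lambda(N-p)[2N-(m+1)]$. The product of $\alpha_T$ with the Thom class in $H^2_{\cX}(Y\times T,\Lambda(1))$ corresponds under purity to $\alpha_T|_{\cX}=0$. Hence the Thom class lifts to some $\zeta\in H^0_{\cX}(Y\times T,A)$.

Theorem \ref{family} applies with $m+1$ in place of $m$. It gives $\gamma_t=dh\cdot\sigma$ for some $\sigma\in H^{-2}(Y,A_t^{an})$. Let $\sigma_0\in H^0(Y,\Lambda)=\Lambda$ be the image of $\sigma$. The image of $\gamma_t$ in $H^2(Y,\Lambda)$ is the class $dh$ of $X$, so $(\sigma_0-1)\,dh=0$. Multiplying by $h^n$, we find that $\sigma_0\equiv 1$ modulo $M'$. On the other hand, the triangle shows that $\sigma_0$ annihilates the cycle class of $\alpha$ modulo $M$. Thus this cycle class vanishes modulo $M'$. Since $M'$ is arbitrary and $H_{m+2}(Y,\ZZ)$ is finitely generated, it is zero.
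\end{proof}

\section{Applications}

We begin by making the numerical condition explicit.

\begin{lemma}\label{numbers}
If $p\geq p_0$, then $\delta(p)>n-2p$.
\end{lemma}

\begin{proof}
The choice $a=p$ in (\ref{delta}) gives $\delta(p)\geq pd-n-1$. This exceeds $n-2p$ when $p(d+2)\geq 2n+2$.

Now let $e=\lceil\sqrt{k+1}\,\rceil$ and $p\geq k+2e$. Take $a=k+1+e$, so that $q=p+1-a\geq e$. Since $(k+1)d\geq n+2$, we get
$$\delta(p)\geq q(ad-n-2+q)>e^2d\geq(k+1)d>n.\qedhere$$
\end{proof}

\begin{corollary}\label{degree}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, and let $p\geq p_0$.

1) For every even $m$ with $2p\leq m<n$, we have $C_{p,m}(X)\simeq\ZZ/d$. Moreover, a class in $H_m(X,\ZZ)\simeq\ZZ$ is supported on a closed algebraic subset of dimension at most $m-p$ if and only if it is divisible by $d$.

2) Every $p$-dimensional subvariety of $X$ has degree divisible by $d$.

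3) If $p<n/2$, the integral Hodge conjecture fails for $p$-cycles on $X$, and the group of Hodge classes modulo algebraic classes is $\ZZ/d$.
\end{corollary}

\begin{proof}
For even $m<n$, the degree identifies $H_m(X,\ZZ)$ with $\ZZ$, and the image of $j^*$ is $d\ZZ$. This subgroup is generated by a linear section of dimension $m/2$. Its class lies in the image of $cyc_{p,m}$, and $m/2\leq m-p$. So 1) follows from Theorem \ref{main} a) and Lemma \ref{numbers}, and 3) is the case $m=2p$. The same two results give 2) for $2p\leq n$. For $2p>n$, 2) follows from the weak Lefschetz theorem.
\end{proof}

For example, a cubic of dimension $100$ has $k=33$. The choice $a=35$ gives $\delta(38)\geq 28>100-76$. So on a very general such cubic, every subvariety of dimension at least $38$ has degree divisible by $3$.

Theorem \ref{main} a) also bounds the size of the exceptional set.

\begin{corollary}\label{locus}
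Let $2\leq 2p\leq n$. The smooth hypersurfaces of degree $d$ in $\PP^{n+1}$ that contain a $p$-dimensional subvariety of degree not divisible by $d$ lie in a countable union of subvarieties of $\PP(V_d)$ of codimension at least $\delta(p)-n+2p$.
\end{corollary}

\begin{proof}
Such a hypersurface has $c(X)\geq\delta(p)-n+2p$, and there are only countably many subvarieties defined over $F$.
\end{proof}

For $p=1$ and $d\geq 2n$ the bound is $d+1-2n$. It is attained by the hypersurfaces that contain a line.

\begin{corollary}\label{list}
Let $n\geq 3$ and $d\geq 3$, with $(n,d)\neq(12,3)$. A very general hypersurface of dimension $n$ and degree $d$ satisfies the integral Hodge conjecture if and only if it contains a linear space of dimension $[\frac{n-1}{2}]$. This happens exactly for cubics of dimension at most $8$ or equal to $10$, quartics of dimension $3$, $4$ or $6$, quintics of dimension $3$ or $4$, and fourfolds of degree $6$ or $7$.
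\end{corollary}

\begin{proof}
Put $r=[\frac{n-1}{2}]$. Suppose that $X$ contains an $r$-plane. Then its homology is generated by linear spaces below the middle degree, and by linear sections above it. In the middle degree, the Hodge classes are rational multiples of a power of $h$, by the Noether--Lefschetz theorem \cite{Vo}. That power is indivisible, by the weak Lefschetz theorem. So the integral Hodge conjecture holds.

By Corollary \ref{degree}, the conjecture fails if $r(d+2)\geq 2n+2$. This inequality says that $r(d-2)\geq 4$ for $n$ odd, and that $r(d-2)\geq 6$ for $n$ even. The pairs $(n,d)$ that violate it are those listed, together with $(12,3)$. Each listed pair satisfies $(r+1)(n+1-r)\geq\binom{d+r}{r}$, so the hypersurface contains an $r$-plane \cite{DM}.
\end{proof}

We turn to the kernels of the s-maps. Voineagu used Nori's theorem to produce cycles in the lowest step of the s-filtration \cite[Corollary 4.10]{Voin}, and Friedlander \cite{Fr} used it to study the higher steps. Both work with rational coefficients and in large degree. The following statement has neither restriction.

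\begin{corollary}\label{griff}
Let $X\subset Y$ be very general. Let $1\leq p\leq r$, with $0<n-2r\leq\delta(p)$. Let $\alpha$ be an $(r+1)$-cycle on $Y$ whose integral homology class is non-zero and is annihilated by $dh$. Then $j^*\alpha$ belongs to $\Griff_r(X)$ and does not belong to $S_{r-p}$.
\end{corollary}

\begin{proof}
We have $j_*j^*[\alpha]=dh\cap[\alpha]=0$, and $j_*$ is injective on $H_{2r}(X,\ZZ)$. So $j^*\alpha$ is homologically trivial. Theorem \ref{main} b), applied to $s^{r-p}\alpha$, shows that $s^{r-p}j^*\alpha\neq 0$.
\end{proof}

\begin{corollary}
1) Let $X\subset\PP^e\times\PP^e$ be a very general hypersurface of bidegree $(3,3)$, and let $p_0$ be given by (\ref{p0}) with $n=2e-1$ and $d=3$. For $p_0\leq r\leq e-2$, the group $\Griff_r(X)/S_{r-p_0}$ has an element of infinite order.

2) Let $r\geq 1$, $n\geq 2r+2$ and $d\geq 2n-2r+1$. There is a smooth projective variety $X$ of dimension $n$ such that $\Griff_r(X)$ contains a cyclic group of order $d$ which injects into the top step $S_r/S_{r-1}$.

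In both cases the intermediate Jacobian for $r$-cycles on $X$ is zero.
\end{corollary}

\begin{proof}
For 1), take
$$\alpha=\sum_{i=0}^{r+1}(-1)^i\,\PP^i\times\PP^{r+1-i}.$$
Its class has infinite order and is annihilated by $h=c_1(\mathcal O(1,1))$. Apply Corollary \ref{griff} to the non-zero multiples of $\alpha$, with $p=p_0$.

For 2), let $G$ be a smooth projective surface with fundamental group $\ZZ/d$, given by the Godeaux--Serre construction. It carries a divisor $D$ of order $d$ both in the Picard group and in homology. Take $Y=G\times\PP^{n-1}$, any very ample $H$, and $\alpha=D\times\PP^r$. Here $\delta(1)=d-n-1\geq n-2r$. Apply Corollary \ref{griff} to $\alpha,2\alpha,\dots,(d-1)\alpha$, with $p=1$.

In both cases $2r+1<n$, so $H_{2r+1}(X,\QQ)=H_{2r+1}(Y,\QQ)=0$.
\end{proof}

\begin{remark}
The strict inequality in Theorem \ref{main} a) cannot be relaxed. Equality holds for lines on hypersurfaces of degree $2n-1$ and for $3$-planes on cubic sevenfolds, and these have degree one. For fixed $d\geq 3$ and large $n$, we do not know whether the leading term $n/d$ of $p_0$ can be lowered. We also do not know whether a very general cubic twelvefold contains a fivefold of degree prime to $3$. Finally, our results concern cycle classes. They do not prove Nori's conjecture for the Chow groups themselves.
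\end{remark}

\section{Appendix}

We prove here the two vanishing results used above. For a variety $T$, let $DM(T)_{\leq b}$ be the triangulated subcategory of $DM(T)$ generated by the objects $f_*\Lambda(b')$, where $f:T'\to T$ is proper and $b'\leq b$.

\begin{proposition}\label{weight}
1) The subcategories $DM(T)_{\leq b}$ are preserved by inverse images. They contain $g_*\Lambda(b)$ for every morphism $g:U\to T$ with $U$ smooth and quasi-projective.

2) Let $\pi:P\to T$ be smooth, and let $K\subset P$ be a closed subset of codimension greater than $b$ in every fibre. Then $H^*_K(P,\pi^*A)=0$ for all $A\in DM(T)_{\leq b}$.

3) If $b<0$, then $H^*_c(T,\Lambda(b))=0$.
\end{proposition}

\begin{proof}
1) The first assertion follows from proper base change. For the second, write $g=\bar g\circ u$, where $\bar g$ is proper and $u:U\to\overline U$ is the complement of a simple normal crossing divisor in a smooth variety. By localization and purity, $u_*\Lambda(b)$ is an iterated extension of $\Lambda(b)$ and of shifts of the objects $\Lambda_D(b-e)$, where $D$ is an intersection of $e\geq 1$ components of the divisor. Now apply $\bar g_*$.

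2) We first note that $DM(T)_{\leq b}$ is generated by the objects $f_*\Lambda(b')$ with $T'$ smooth. Indeed, let $\rho:T''\to T'$ be a resolution of singularities, and let $D\subset T'$ be a nowhere dense closed subset outside which $\rho$ is an isomorphism. By localization and proper base change, the morphisms $\Lambda\to\rho_*\Lambda$ and $\Lambda_D\to\rho_*\Lambda_{\rho^{-1}D}$ have the same cone. The claim follows by induction on $\dim T'$.

So let $A=f_*\Lambda(b')$, with $T'$ smooth. Base change gives
$$H^*_K(P,\pi^*A)=H^*_{K'}(P',\Lambda(b')),$$
where $P'=P\times_TT'$ is smooth and $K'=K\times_TT'$ has codimension greater than $b$ in $P'$. Stratify $K'$ by smooth varieties. By purity, a stratum of codimension $e$ contributes its motivic cohomology in weight $b'-e<0$, which is zero.

3) For a compactification $u:T\to\overline T$, the object $u_!\Lambda(b)$ lies in $DM(\overline T)_{\leq b}$, by localization. Apply 2) over $\overline T$, with $P=K=\overline T$.
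\end{proof}

The second result concerns sheaves in the classical topology. Note that nothing is assumed about the morphism $\phi$.

\begin{proposition}\label{depth}
Let $g:U\to V_d$ be a quasi-finite morphism, with $U$ smooth of pure dimension $\dim V_d-c$. Let $W$ and $W'$ be connected smooth varieties, let $\phi:W\to V_d$ be a morphism, and put $\cG=\phi^*Rg_*\Lambda$. Let $\Sigma\subset W$ be locally closed, and let $K\subset W'\times\Sigma$ be a closed subset of codimension at least $r$ in every fibre over $\Sigma$. Write $i_K:K\to W'\times W$ for the inclusion. Then $i_K^!\,pr_W^*\cG$ has no cohomology sheaves in degrees less than
$$2r+\codim_W\Sigma-c.$$
\end{proposition}

\begin{proof}
By d\'evissage we may assume that $M$ is prime. We use the middle perverse t-structure. Direct image by a quasi-finite morphism is left t-exact \cite[2.2.5]{BBD}, so $Rg_*\Lambda$ lies in ${}^pD^{\geq\dim V_d-c}$. Its inverse image on $W\times V_d$ then lies in ${}^pD^{\geq\dim W+\dim V_d-c}$.

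The graph of $\phi$ is cut out in $W\times V_d$ by $\dim V_d$ functions. Restriction to the zero locus of one function lowers the perverse lower bound by at most one, as a consequence of Artin's vanishing theorem \cite[4.1.10]{BBD}. Hence
$$\cG\in{}^pD^{\geq\dim W-c}(W).$$
The functor $i_\Sigma^!$ is left t-exact, and ${}^pD^{\geq 0}(\Sigma)\subset D^{\geq-\dim\Sigma}(\Sigma)$. So $i^!_\Sigma\cG$ lies in $D^{\geq\codim\Sigma-c}$.

Let $\kappa:K\to\Sigma$ be the projection, and let $w=\dim W'$. Since $W'$ is smooth,
$$i_K^!\,pr_W^*\cG=i_K^!\,pr_W^!\cG[-2w]=\kappa^!i_\Sigma^!\cG[-2w].$$
The fibres of $\kappa$ have dimension at most $w-r$. Thus $R\kappa_!$ has cohomological dimension at most $2(w-r)$, and its right adjoint $\kappa^!$ sends $D^{\geq 0}$ into $D^{\geq-2(w-r)}$. The proposition follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{Zeroes of polynomials over finite fields}, Amer. J. Math. 86 (1964).

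\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Bh} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BE} S. Bloch and H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996).

\bibitem{CD1} D.-C. Cisinski and F. D\'eglise, \emph{Integral mixed motives in equal characteristic}, Doc. Math., Extra Volume Merkurjev (2015); arXiv:1410.6359.

\bibitem{CD2} D.-C. Cisinski and F. D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).

\bibitem{DM} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. 312 (1998).

\bibitem{Fr} E. Friedlander, \emph{Relative Chow correspondences and the Griffiths group}, Ann. Inst. Fourier 50 (2000), 1073--1098.

\bibitem{FHW} E. Friedlander, C. Haesemeyer and M. Walker, \emph{Techniques, computations, and conjectures for semi-topological K-theory}, Math. Ann. 330 (2004).

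\bibitem{FL} E. Friedlander and H. B. Lawson, \emph{Duality relating spaces of algebraic cocycles and cycles}, Topology 36 (1997).

\bibitem{FM} E. Friedlander and B. Mazur, \emph{Filtrations on the homology of algebraic varieties}, Mem. Amer. Math. Soc. 110 (1994).

\bibitem{FW} E. Friedlander and M. Walker, \emph{Rational isomorphisms between K-theories and cohomology theories}, Invent. Math. 154 (2003).

\bibitem{FuL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, in Lecture Notes in Math. 862, Springer, 1981.

\bibitem{GH} P. Griffiths and J. Harris, \emph{On the Noether--Lefschetz theorem and some remarks on codimension-two cycles}, Math. Ann. 271 (1985).

\bibitem{HW} W. Hu and P. Wu, \emph{The integral Lawson cycle map and the coniveau of one-cycles}, arXiv:2612.14622.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

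\bibitem{Ko} J. Koll\'ar, \emph{Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem{Le} J. Lewis, \emph{Cylinder homomorphisms and Chow groups}, Math. Nachr. 160 (1993).

\bibitem{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture notes on motivic cohomology}, Amer. Math. Soc., 2006.

\bibitem{No} M. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993).

\bibitem{Par} K. Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. 139 (1994).

\bibitem{Pau} M. Paulsen, \emph{On the degree of algebraic cycles on hypersurfaces}, J. Reine Angew. Math. 790 (2022); arXiv:2109.06303.

\bibitem{SoV} C. Soul\'e and C. Voisin, \emph{Torsion cohomology classes and algebraic cycles on complex projective manifolds}, Adv. Math. 198 (2005).

\bibitem{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

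\bibitem{Voe} V. Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{Voin} M. Voineagu, \emph{Cylindrical homomorphisms and Lawson homology}, arXiv preprint, April 2009.

\bibitem{Vo} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
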